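\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\Car}{\mathsf C}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
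\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}

\title{$p$-torsion in Chow groups of abelian threefolds over $\overline{\F}_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be odd. We prove that the Chow group of one-cycles on an abelian threefold over $\overline{\F}_p$ has infinite $p$-torsion, and is infinite modulo $p$, exactly when the $p$-rank is at most one. The cycles are detected by iterated Cartier operators, and they are obtained by deforming rigid curves from a supersingular point to the closure of a Hecke orbit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field, and let $\ell$ be a prime different from the characteristic. By the work of Merkurjev and Suslin, the group $\CH^2(X)[\ell]$ is finite (see \cite{CSS}). The group $\CH^2(X)/\ell$ need not be. Schoen \cite{Sch02} found the first examples in characteristic zero. Totaro \cite{Tot} showed that it is infinite for a very general complex abelian threefold and every $\ell$, and Scavia \cite{Sca} gave examples over $\overline{\Q}$ for almost all $\ell$. Over $\overline{\F}_p$, the question of whether motivic cohomology with finite coefficients is finite is raised in \cite[\S4]{Gei}.

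Schoen \cite{Sch95} showed that the Griffiths group $\Griff^2$ of an abelian threefold over $\overline{\F}_p$ can be infinite. The subgroups he found are divisible, so they do not bear on this question. At the prime $p$, the results of Gros and Suwa \cite{GS} give finiteness of $\CH^2(X)[p]$ when the Hodge--Witt cohomology of $X$ is finitely generated, but give no bound otherwise. Gordon and Joshi \cite{GJ} proved that $\Griff^2$ of a supersingular abelian variety over $\overline{\F}_p$ is $p$-primary, and left this group undetermined.

We settle the finiteness problem at $p$ for all abelian threefolds in odd characteristic.

\begin{theorem}\label{main}
Let $p$ be an odd prime and let $A$ be an abelian threefold over $\overline{\F}_p$. The following are equivalent.
\begin{enumerate}
\item The $p$-rank of $A$ is at most $1$.
\item $\CH^2(A)/p$ is infinite.
\item $\Griff^2(A)[p]$ is infinite.
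\item $\CH^2(A)[p]$ is infinite.
\end{enumerate}
\end{theorem}

There is no hypothesis on the $a$-number or the endomorphisms of $A$, and $A$ need not admit a polarization of degree prime to $p$. For instance, the theorem applies to every threefold with slopes $1/3$ and $2/3$. Such a threefold is simple, and its $p$-divisible group has no ordinary or supersingular part. Since $\CH^2(A)/p$ embeds in the motivic cohomology group $H^4(A,\Z/p(2))$, we obtain the following.

\begin{corollary}
Let $p$ be odd. The motivic cohomology with $\Z/p$-coefficients of every abelian threefold over $\overline{\F}_p$ of $p$-rank at most $1$ is infinite. Among abelian threefolds over $\overline{\F}_p$, the finiteness of $\CH^2[p]$ and of $\CH^2/p$ is invariant under all isogenies, including inseparable ones.
\end{corollary}

\begin{remark}
Condition (1) says that the Artin--Mazur formal group $\Phi^3(A)$ of \cite{AM} is $\widehat{\mathbf G}_a$, and this is how it enters the proof (see Proposition~\ref{exist}). Our arguments do not cover $p=2$, and the deformation theory we use is special to dimension three.
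\end{remark}

\begin{remark}
The supersingular case of Theorem~\ref{main} contradicts the main theorem of \cite{Gre}, which states that torsion cycles of codimension two on a supersingular abelian variety are algebraically trivial. This case uses only Sections~\ref{sec2} and~\ref{sec3}, together with the fact that homologically trivial one-cycles are torsion.
\end{remark}

The proof has three steps. In Section~\ref{sec2}, we integrate classes $\theta\in H^1(A,\Omega^1/B_n\Omega^1)$ over one-cycles, where $B_n\Omega^1$ is the kernel of the $n$-th power of the Cartier operator. The integral is invariant under algebraic equivalence. When the $p$-rank is at most $1$, there are nonzero classes $\theta$ that are odd under $[-1]$. In Section~\ref{sec3}, a computation on Fermat curves gives the following.

\begin{proposition}\label{intross}
Let $A$ be a supersingular abelian threefold over $\overline{\F}_p$, and let $\theta$ be a nonzero odd class. Then $\int_z\theta$ takes infinitely many values as $z$ runs through the one-cycles on $A$.
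\end{proposition}

This computation relies on the large supply of maps from Fermat curves to a supersingular $A$, and a general $A$ has no such supply. The main step, carried out in Section~\ref{sec4}, is to move cycles off the supersingular locus. We show that every homologically trivial one-cycle deforms in every direction, after adding cycles on which odd classes integrate to zero.

\begin{theorem}\label{lift}
Let $\cA$ be an abelian scheme of relative dimension three over $\overline{\F}_p[[t]]$ with supersingular special fibre $A$, and let $H$ be an ample line bundle on $\cA$. Let $z$ be a homologically trivial one-cycle on $A$. Then there are a nodal curve $\cC$ over $\overline{\F}_p[[t]]$ and a morphism $\cC\to\cA$ whose special fibre has class
\[
z+cH^2+\textstyle\sum_j m_j[E_j]\in\CH^2(A),
\]
where $c,m_j\in\Z$ and the $E_j$ are translates of elliptic curves in $A$.
\end{theorem}

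The reason is that any three $\overline{\F}_p$-points of $A$ lie on a translate of an elliptic curve. Attaching such trisecants to a curve removes its infinitesimal deformations one at a time, until only translations remain. The resulting curve is semiregular in the sense of Bloch \cite{Blo}. We show directly that it deforms whenever its class does, even if $p$ divides the degree of the polarization. Modifying a normal bundle by attaching curves is a standard device; see \cite{GHS}.

Finally, in Section~\ref{sec5} we apply Theorem~\ref{lift} to a family in which the prime-to-$p$ isogeny class of $A$ is dense. Such a family can be chosen with a supersingular fibre, by work of Chai \cite{Chai}. The use of Hecke orbits to produce infinitely many cycles on abelian threefolds goes back to Nori \cite{Nori}.

\subsection*{Conventions}
Throughout, $p$ is odd and $k=\overline{\F}_p$. A \emph{nodal curve} over a scheme is a flat projective family of geometrically connected curves with at most nodes. Homological equivalence refers to $\ell$-adic cohomology for a fixed $\ell\ne p$; for one-cycles on an abelian variety it agrees with numerical equivalence. If $M$ is a $p$-primary cohomology group of an abelian scheme, then $M^-$ denotes the summand on which $[-1]$ acts by $-1$, and its elements are called \emph{odd}. We write $A^\vee$ for the dual abelian variety and $\Car$ for the Cartier operator.

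\section{Iterated Cartier operators and an invariant of one-cycles}\label{sec2}

In this section we construct the invariant that detects our cycles. We write $\kappa$ for an algebraically closed field of characteristic $p$.

\begin{construction}
Let $X$ be smooth over an $\F_p$-scheme $T$. We have the subsheaves
\[
0=B_0\subset B_1=d\cO_X\subset B_2\subset\cdots\subset\Omega^1_{X/T}
\]
of \cite[0.2.2]{Ill79}. The sheaves $B_n$ and $\Omega^1_{X/T}/B_n$ are vector bundles on the Frobenius twist $X^{(p^n)}$. They are functorial in $X$ and compatible with base change on $T$. We set
\[
Q_n(X):=H^1(X,\Omega^1_{X/T}/B_n).
\]
There are projections $Q_{n-1}(X)\to Q_n(X)$.

Suppose that $T=\Spec\kappa$. Then $B_n$ is the kernel of $\Car^n$, and $\Car^{n-1}$ identifies $B_n/B_{n-1}$ with $B_1$. The inverse Cartier operator gives a $p$-linear map $\Car^{-1}\colon Q_{n-1}(X)\to Q_n(X)$. We have exact sequences
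\begin{equation}\label{devissage}
Q_{n-1}(X)\to Q_n(X)\to H^2(X,B_1),\qquad H^2(X,\cO)\to H^2(X,B_1)\to H^3(X,\cO),
\end{equation}
where the second comes from $0\to\cO\xrightarrow{F}\cO\to B_1\to0$. We denote the composite $Q_n(X)\to H^3(X,\cO)$ by $\partial_n$. It is $p^{-n}$-linear and functorial in $X$.
\end{construction}

\begin{construction}[Integration]\label{integral}
Let $T=\Spec S$ with $S$ a noetherian domain of characteristic $p$. Let $f\colon\cC\to X$ be a $T$-morphism from a nodal curve to a smooth $T$-scheme. Let $\omega$ be the relative dualizing sheaf of $\cC$, and let $\cB\subset\omega$ consist of the sections that lie in $B_n$ on the smooth locus. It is a coherent sheaf on $\cC^{(p^n)}$, so $H^2(\cC,\cB)=0$.

We claim that the map $H^1(\cC,\cB)\to H^1(\cC,\omega)\simeq S$ is zero. Since $S$ is reduced, this can be checked on geometric fibres. There we compute with a cover by two affine opens whose complements consist of smooth points. The trace of a cocycle is then a sum of residues at smooth points. These residues vanish on sections of $B_n$, because $\Res(\Car\eta)^p=\Res(\eta)$.

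Thus the trace identifies $H^1(\cC,\omega/\cB)$ with $S$, and pullback defines an $S$-linear map
\[
\int_f\colon Q_n(X)\to H^1(\cC,\omega/\cB)\simeq S.
\]
It is compatible with base change and with the projections $Q_{n-1}\to Q_n$. Over $\kappa$, it is the sum of the integrals over the components of the normalization, and
\begin{equation}\label{frob}
\int_f\Car^{-1}\theta=\Big(\int_f\theta\Big)^p.
\end{equation}
For $X$ projective over $\kappa$, we define $\int_z$ for a one-cycle $z$ by linearity, using the normalizations of its components. Then $\int_f=\int_{f_*[\cC]}$, since pullback along a map of smooth curves multiplies the trace by the degree.
\end{construction}

\begin{lemma}\label{alg}
Let $A$ be an abelian threefold over $\kappa$ and $\theta\in Q_n(A)$. Then $\int_z\theta$ depends only on the algebraic equivalence class of $z$. If $\theta$ is odd, its integral vanishes on products of two divisors and on translates of elliptic curves.
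\end{lemma}

\begin{proof}
Algebraic equivalence is generated by differences of fibres of surfaces in $A\times T$ flat over a smooth connected projective curve $T$. After a finite base change on $T$, such a surface is, as a cycle, a sum of images of regular semistable families $\cC\to T$. The rational map from $\cC$ to $A$ is a morphism, since $A$ is an abelian variety. By Construction~\ref{integral}, the integral of $\theta$ over the fibres is a regular function on $T$, so it is constant.

A cycle $z$ as in the last assertion is algebraically equivalent to $[-1]_*z$. Hence $\int_z\theta=-\int_z\theta$ for odd $\theta$.
\end{proof}

In particular, each $\theta$ defines a homomorphism $\CH^2(A)/p\to\kappa$. The next result supplies odd classes. The relation between $B_n$ and the height of the Artin--Mazur group that it uses is that of van der Geer and Katsura \cite{vdGK}.

\begin{proposition}\label{exist}
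Let $A$ be an abelian threefold over $\kappa$ of $p$-rank at most $1$. Then $Q_{10}(A)^-\ne0$.
\end{proposition}

\begin{proof}
The involution $[-1]$ acts on $H^j(A,\Omega^i)$ by $(-1)^{i+j}$. By d\'evissage it acts on $H^j(A,W_n\cO)$ by $(-1)^j$, so the connecting maps of the sequences $0\to W_{n-1}\cO\xrightarrow{V}W_n\cO\to\cO\to0$ vanish. Therefore $M:=H^3(A,W\cO)$ is $V$-complete and $V$-torsion free, with $M/V^n=H^3(A,W_n\cO)$ of length $n$. In other words, $M$ is the Cartier module of a smooth formal group of dimension one.

By \cite[II.3.5]{Ill79}, $M[1/p]$ is the part of $H^3_{\mathrm{crys}}(A)[1/p]$ of slope less than $1$. The three smallest slopes of $H^1_{\mathrm{crys}}(A)$ are $(0,\frac12,\frac12)$, $(\frac13,\frac13,\frac13)$ or $(\frac12,\frac12,\frac12)$, so $M[1/p]=0$. The formal group is therefore $\widehat{\mathbf G}_a$, and $F=0$ on $M$.

Now use the exact sequence $0\to W_n\cO\xrightarrow{F}W_n\cO\to B_n\to0$ of \cite[I.3.11]{Ill79}. It shows that $H^2(A,B_n)^-$ has dimension $n$. The group $Q_n(A)^-$ surjects onto the kernel of $H^2(A,B_n)^-\to H^2(A,\Omega^1)$, and $H^2(A,\Omega^1)$ has dimension $9$.
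\end{proof}

\section{Fermat curves and supersingular threefolds}\label{sec3}

In this section we prove Proposition~\ref{intross}. The cycles will be images of twisted diagonals in the cube of a Fermat curve.

\begin{notation}
Let $q=p^n$, and let $C$ be the smooth plane curve $x^{q+1}+y^{q+1}+1=0$ over $k$. It is maximal over $\F_{q^2}$, so its Jacobian $J$ is supersingular. The group $G=\mu_{q+1}^2$ acts on $C$, and we identify its characters, or \emph{weights}, with $(\Z/(q+1))^2$. The forms
\[
\omega_{a,b}=x^{a-1}y^{b-1}\,dx/y^q\qquad(a,b\ge1,\ a+b\le q)
\]
are a basis of $H^0(C,\Omega^1)$, and $\omega_{a,b}$ has weight $(a,b)$. Put
\[
\alpha_1=(1,1),\qquad\alpha_2=(1,-2),\qquad\alpha_3=(-2,1).
\]
Since $p^n\equiv-1$, the weights $p^j\alpha_i$ are indexed by $j\in\Z/2n$. From the basis above and Serre duality, $p^j\alpha_i$ occurs in $H^0(C,\Omega^1)$ exactly for $0\le j<n$, and in $H^1(C,\cO)$ exactly for $-n\le j<0$. All multiplicities are one. Let $\eta_i$ be the basis form of weight $p^{n-1}\alpha_i$, and let $b_i\in H^1(C,\cO)$ be the dual vector. It has weight $p^{-1}\alpha_i$.
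\end{notation}

The group $G^3$ acts on $C^3$. We write $\alpha=(\alpha_1,\alpha_2,\alpha_3)$, and $\Delta\subset C^3$ for the small diagonal.

\begin{lemma}\label{diag}
Let $1\le m\le n$.
\begin{enumerate}
\item The weight $p^j\alpha$ does not occur in $Q_m(C^3)$ for $m\le j\le n$.
\item The part of $Q_m(C^3)$ of weight $p^{m-1}\alpha$ is a line, and $\int_\Delta$ is nonzero on it.
\end{enumerate}
\end{lemma}

\begin{proof}
By the K\"unneth formula, no weight $p^j\alpha$ occurs in $H^2(C^3,\cO)$ or in $Q_0(C^3)=H^1(C^3,\Omega^1)$. The weight $p^j\alpha$ occurs in $H^3(C^3,\cO)$ exactly for $-n\le j<0$, with multiplicity one. By \eqref{devissage}, its multiplicity in $Q_m(C^3)$ is at most the number of $i\in\{1,\dots,m\}$ with $j-i\in\{-n,\dots,-1\}$ modulo $2n$. This proves (1), and shows that the multiplicity in (2) is at most one. By \eqref{frob}, it remains to find a class in $Q_1(C^3)$ of weight $\alpha$ with nonzero integral over $\Delta$.

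The regular forms $\omega_{1,1}=d(x/y^q)$ and $\omega_{1,q-1}=d(-xy^{q-1})$ have weights $\alpha_1$ and $\alpha_2$. They are killed by $\Car$, so they are locally exact. Write $\mathrm{pr}_2^*\omega_{1,q-1}=dg$ locally on $C^3$. The class of $g\cdot\mathrm{pr}_1^*\omega_{1,1}$ in $\Omega^1/B_1$ does not change when a $p$-th power is added to $g$. It therefore defines a global section $s$ of $\Omega^1/B_1$ (compare Raynaud's pairing \cite[\S4]{Ray}). The sheaf $\Omega^1/B_1$ is an $\cO$-module through Frobenius, so we may form
\[
\theta_0=\mathrm{pr}_3^*b_3\cup s\in Q_1(C^3).
\]
This class has weight $\alpha$. On $\Delta$, the section $s$ is represented generically by
\[
-\frac{x\,dx}{y}=\frac{y^q}{x^q}\,dx-\frac{y^q}{x^{2q}}\,\frac{dy}{y}.
\]
Applying the Cartier operator and using $dy=-x^q\,dx/y^q$, we get
\[
\Car(s|_\Delta)=-\frac{y^{q/p}}{x^{2q/p}}\,\frac{dy}{y}=\omega_{q+1-2q/p,\;q/p}=\eta_3.
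\]
Hence $\int_\Delta\theta_0=\langle b_3,\eta_3\rangle^p\ne0$.
\end{proof}

\begin{lemma}\label{maps}
Let $A$ be a supersingular abelian threefold over $k$. If $n$ is sufficiently divisible, there is a morphism $\varphi\colon C^3\to A$ such that the composite of $\varphi^*\colon H^3(A,\cO)\to H^3(C^3,\cO)$ with the projection to weight $p^{-1}\alpha$ is injective.
\end{lemma}

\begin{proof}
Fix $i\in\{1,2,3\}$. A morphism $\psi\colon C\to A$ gives a linear form $\lambda_i(\psi)=\langle\psi^*(-),\eta_i\rangle$ on $H^1(A,\cO)$. We claim that these forms span the dual of $H^1(A,\cO)$. Up to translation, $\psi$ is the same as a homomorphism $A^\vee\to J$. Under this correspondence $\lambda_i(\psi)\in H^0(A^\vee,\Omega^1)$ is, up to sign, the pullback of $\eta_i\in H^0(J,\Omega^1)$.

The sum $P$ of the weight spaces $p^j\alpha_i$, $j\in\Z/2n$, is a direct summand of the Dieudonn\'e module $H^1_{\mathrm{crys}}(J)$. Each of these weight spaces has rank one. The Hodge filtration on $P/p$ is $VP/pP=\ker F$. Thus $F$ is bijective from index $j$ to index $j+1$ for $n\le j<2n$, and $V$ is bijective from index $j+1$ to index $j$ for $0\le j<n$. Let $e$ be a generator in index $n$. Then $F^ne$ and $V^ne$ are both generators in index $0$, and after rescaling $e$ we may assume that they are equal. So $P$ is the Dieudonn\'e module with one generator $e$ and the single relation $F^ne=V^ne$. The reduction of $Ve$ is a nonzero multiple of $\eta_i$.

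Let $M=H^1_{\mathrm{crys}}(A^\vee)$. For $n$ sufficiently divisible, $A^\vee$ has a model over $\F_{p^{2n}}$ whose Frobenius is $p^n$. Then $M$ is spanned over $W(k)$ by elements $u$ with $F^{2n}u=p^nu$, that is, with $F^nu=V^nu$. Each such $u$ is the image of $e$ under a map of Dieudonn\'e modules $H^1_{\mathrm{crys}}(J)\to M$, and the elements $Vu$ span $VM/pM=H^0(A^\vee,\Omega^1)$. As $A^\vee$ and $J$ are supersingular, every such map comes from $\Hom(A^\vee,J)\otimes\Z_p$. This proves the claim.

Choose $\psi_1,\psi_2,\psi_3$ such that the forms $\lambda_i=\lambda_i(\psi_i)$ are linearly independent, and put $\varphi=\sum_i\psi_i\circ\mathrm{pr}_i$. Let $u_1,u_2,u_3$ be a basis of $H^1(A,\cO)$. The coefficient of $b_1\otimes b_2\otimes b_3$ in $\varphi^*(u_1\cup u_2\cup u_3)$ is $\det(\lambda_i(u_j))\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{intross}]
Let $0\ne\theta\in Q_m(A)^-$. The groups $Q_0(A)$ and $H^2(A,\cO)$ have no odd part. By \eqref{devissage}, after lowering $m$ we may assume that $\partial_m\theta\ne0$.

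Suppose that $\int_z\theta$ takes finitely many values. They lie in some finite field $\F_{p^r}$. Choose a sufficiently divisible $n\ge m+r$, and $\varphi$ as in Lemma~\ref{maps}. Consider the function
\[
I\colon G^3\to\F_{p^r},\qquad I(g)=\int_\Delta g^*\varphi^*\theta=\sum_\chi I_\chi\,\chi(g).
\]
Here $I_\chi\in k$ is the integral over $\Delta$ of the component of $\varphi^*\theta$ of weight $\chi$.

The class $\partial_m\varphi^*\theta=\varphi^*\partial_m\theta$ has a nonzero component of weight $p^{-1}\alpha$. Hence $\varphi^*\theta$ has a nonzero component of weight $p^{m-1}\alpha$, and $I_{p^{m-1}\alpha}\ne0$ by Lemma~\ref{diag}(2). The identity $I^{p^r}=I$ then gives $I_{p^{m-1+r}\alpha}\ne0$. This contradicts Lemma~\ref{diag}(1).
\end{proof}

\section{Rigid curves and their deformations}\label{sec4}

In this section we prove Theorem~\ref{lift}. Let $A$ be an abelian threefold over $k$, and fix a volume form $\det$ on $\Lie A$. An unramified morphism $f\colon C\to A$ from a nodal curve has a normal bundle $N_f$ of rank two, defined by the exact sequence
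\begin{equation}\label{conormal}
0\to N_f^\vee\to f^*\Omega^1_A\to\Omega^1_C\to0.
\end{equation}
The volume form identifies $\wedge^2N_f$ with $\omega_C$. We call the sections of $N_f$ coming from $\Lie A$ \emph{translations}.

\begin{definition}
An unramified morphism $f\colon C\to A$ from a stable curve is \emph{rigid} if every global section of $N_f$ is a translation.
\end{definition}

\begin{construction}
Let $f\colon C\to A$ be a morphism from a nodal curve. Let $B$ be the product of the Jacobians of the components of the normalization, with its principal polarization $\lambda_B$. Pullback of line bundles gives $h\colon A^\vee\to B$, and we set
\[
\mu(f)=h^\vee\lambda_Bh\colon A^\vee\to A.
\]
On Tate modules, $\mu(f)$ is given, up to a universal sign, by the homology class of $f_*[C]$ in $(\wedge^2T_\ell A)(-1)$. So $\mu$ extends to an additive function on one-cycles modulo homological equivalence. If $H$ is ample with associated isogeny $\phi_H\colon A\to A^\vee$, the same description gives
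\begin{equation}\label{mu}
\mu(H^2)\circ\phi_H=\tfrac13(H^3)\cdot\mathrm{id}_A.
\end{equation}
\end{construction}

The following is a form of the semiregularity theorem \cite{Blo} in characteristic $p$. It allows $\mu(f)$ to be inseparable.

\begin{proposition}\label{deform}
Let $\cA$ be an abelian scheme over $k[[t]]$ with special fibre $A$, and let $f\colon C\to A$ be rigid. Suppose that $\mu(f)$ extends to a homomorphism $\mu\colon\cA^\vee\to\cA$. Then $f$ extends to a morphism $\cC\to\cA$ from a stable curve over $k[[t]]$.
\end{proposition}

\begin{proof}
We use a subscript $j$ for objects over $k[t]/t^{j+1}$. By Grothendieck's existence theorem, it is enough to extend any deformation $f_j\colon C_j\to A_j$ of $f$ by one step. Choose a lifting $C_{j+1}$ of $C_j$. The obstruction to lifting $f_j$ to $C_{j+1}\to A_{j+1}$ is a class
\[
o\in H^1(C,\cO)\otimes\Lie A.
\]
From \eqref{conormal} we have an exact sequence
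\[
\Ext^1(\Omega^1_C,\cO)\to H^1(C,\cO)\otimes\Lie A\to H^1(C,N_f),
\]
and changing $C_{j+1}$ changes $o$ by an arbitrary element in the image of the first map. So we must show that $o$ maps to zero in $H^1(C,N_f)$.

Since $N_f^\vee\otimes\omega_C\simeq N_f$, the group $H^1(C,N_f)$ is dual to $H^0(C,N_f)$, which consists of translations. Let $f_*\colon H^1(C,\cO)\to\Lie A$ be dual to pullback of one-forms. The image of $\xi\otimes u$ pairs with the translation $u'$ to give $\pm\det(f_*\xi,u,u')$. It therefore suffices to show that $o$ is killed by
\[
\sigma\colon H^1(C,\cO)\otimes\Lie A\to\wedge^2\Lie A=H^2(A^\vee,\cO),\qquad\xi\otimes u\mapsto f_*\xi\wedge u.
\]

The group scheme $\Pic^0(C_{j+1})$ is an extension of an abelian scheme $B_{j+1}$ by a torus, and $\lambda_B$ extends to $B_{j+1}$. (Apply \cite[Ch.~II and III.8]{FC} to the versal deformation of $C$.) Let $L$ be the pullback of the Poincar\'e bundle along $(1,\lambda_B)$. It is a line bundle on $B_{j+1}$ with $\phi_L=2\lambda_B$.

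Pullback along $f_j$ gives a morphism $A_j^\vee\to\Pic^0(C_j)$. The obstruction to lifting it lies in $H^1(A^\vee,\cO)\otimes H^1(C,\cO)$ and equals $\pm o$. Indeed, both classes are the obstruction to lifting the pullback of the Poincar\'e bundle from $C_j\times A_j^\vee$ to $C_{j+1}\times A_{j+1}^\vee$. Let $h_j\colon A_j^\vee\to B_j$ be the induced map. Its obstruction $o(h_j)$ is the image of $\pm o$ in $H^1(A^\vee,\cO)\otimes\Lie B$.

Pulling back $L$ along local liftings of $h_j$, we see that the obstruction to lifting $h_j^*L$ to $A_{j+1}^\vee$ is the contraction of $o(h_j)$ with $c_1(L)\in H^1(B,\Omega^1)$. The class $c_1(L)$ is, up to sign, the differential of $2\lambda_B$. The differential of $h^\vee\lambda_B$ induces $\pm f_*$ on $H^1(C,\cO)$. So this obstruction is $\pm2\sigma(o)$.

On the other hand, $\phi_{h_j^*L}$ and $2\mu$ agree over $k$, so they agree on $A_j^\vee$. Thus $h_j^*L$ differs from the pullback of the Poincar\'e bundle along $(1,\mu)$ by a point of the smooth scheme $\Pic^0(\cA^\vee)$. Hence $h_j^*L$ lifts, and $\sigma(o)=0$ because $p$ is odd.
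\end{proof}

For the rest of this section, $A$ is supersingular. Fix an elliptic curve $e_0\colon E\hookrightarrow A$, and let $v\in\Lie A$ span its tangent line. Any $e\in\Hom(E,A)$ congruent to $e_0$ modulo $p$ has the same differential as $e_0$.

\begin{lemma}\label{three}
Let $a,b\in A(k)$, $e_1\in\Hom(E,A)$ and $s\ge1$. The homomorphisms $e\equiv e_1\pmod{p^s}$ whose image contains $a$ and $b$ include a coset of a subgroup of finite index in $\Hom(E,A)$.
\end{lemma}

\begin{proof}
The group $A(k)$ is torsion and has no $p$-torsion. So $a,b\in A[M]$ for some $M$ prime to $p$. The group $\Hom(E,A)$ has rank $12$, so the injection $\Hom(E,A)/M\to\Hom(E[M],A[M])$ is bijective. Some map $E[M]\to A[M]$ has both $a$ and $b$ in its image. Now apply the Chinese remainder theorem.
\end{proof}

\begin{lemma}\label{general}
Let $z$ be a homologically trivial one-cycle on $A$, and let $H$ be ample. There is an unramified morphism $f\colon C\to A$ from a smooth connected curve of genus at least $3$, nowhere tangent to $v$, with $f_*[C]=z+cH^2$ in $\CH^2(A)$ for some $c\in\Z$.
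\end{lemma}

\begin{proof}
The structure sheaves of the components of $z$ give a class $\xi\in K_0(A)$ of rank zero with $c_1(\xi)=0$ and $c_2(\xi)=-z$. Every vector bundle is a subbundle of some $(H^{\otimes m})^{\oplus a}$, so a class $\xi+a[H^{\otimes m}]$ is represented by a vector bundle. Twist it by a power of $H$ to get a bundle $\mathcal E$, say of rank $r$, such that $\cO(1)$ is very ample on $P=\mathbf P(\mathcal E)$. Let $C\subset P$ be the intersection of $r+1$ general hyperplanes. It is a smooth connected curve, and its class on $A$ is $c_1(\mathcal E)^2-c_2(\mathcal E)=z+cH^2$ for some $c$.

The preimage of the line $kv$ in the tangent bundle of $P$ is a subbundle of rank $r$. The pairs consisting of a point of $P$ and a line in this subbundle form a variety of dimension $2r+1$. Containing a given pair imposes $2r+2$ conditions on the hyperplanes. So a general $C$ is nowhere tangent to the subbundle. This says that $f\colon C\to A$ is unramified and nowhere tangent to $v$. In particular $c>0$. Then $\mu(f)$ is an isogeny by \eqref{mu}, so $C$ has genus at least $3$.
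\end{proof}

\begin{construction}[Attaching an elliptic curve]
Let $f\colon C\to A$ be an unramified morphism from a nodal curve. Let $P_1,\dots,P_r$ be smooth points of $C$ with distinct images, at which $f$ is not tangent to $v$. Choose a nonzero tangent vector $t_i$ to $C$ at $P_i$, and put $w_i=\det(t_i,v,-)$. This is a nonzero linear form on the plane $\Lie A/kv$, and also on the fibre of $N_f$ at $P_i$.

Let $E'\to A$ be an unramified morphism from a smooth curve of genus one, with tangent direction $v$, whose image contains all the $f(P_i)$. Gluing each $P_i$ to a point of $E'$ over $f(P_i)$ gives an unramified morphism $f'\colon C'=C\cup E'\to A$.
\end{construction}

\begin{lemma}\label{attach}
Suppose that $w_1$ and $w_2$ are linearly independent on $\Lie A/kv$.
\begin{enumerate}
\item If $r=2$, restriction to $C$ identifies $H^0(C',N_{f'})$ with $H^0(C,N_f)$.
\item Let $r=3$, and write $w_3=a_1w_1+a_2w_2$. For $\tau\in H^0(C,N_f)$ put
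\[
\rho(\tau)=w_3(\tau(P_3))-a_1w_1(\tau(P_1))-a_2w_2(\tau(P_2)).
\]
If $\rho\neq0$, restriction to $C$ identifies $H^0(C',N_{f'})$ with $\ker\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $P_i$, choose formal coordinates on $A$ in which $C'$ is given by $xy=u=0$, with $t_i=\partial_x$ and $v=\partial_y$ at the origin. A local section of $N_{f'}$ is a first-order deformation $xy=\epsilon g$, $u=\epsilon g'$. Put $c_i=g(0)$. On $C$ the section gives a normal field $\tau'$ with polar part $c_iv/x$. On $E'$ it gives a normal field $\tau''$ with polar part $c_it_i/y$. Conversely, two regular normal fields $\tau'$ and $\tau''$ glue at $P_i$ exactly when
\begin{equation}\label{glue}
w_i(\tau'(P_i))=w_i(\tau''(P_i)).
\end{equation}

Consider a global section of $N_{f'}$. The normal bundle of $E'$ is $(\Lie A/kv)\otimes\cO$. So the residue theorem on $E'$ gives $\sum c_it_i\in kv$, that is, $\sum c_iw_i=0$. In case (1), this forces all $c_i$ to vanish.

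In case (2), it shows that $(c_1,c_2,c_3)=c_3(-a_1,-a_2,1)$. For any $\tau\in H^0(C,N_f)$, the section $\tau'\wedge\tau$ of $\omega_C(\sum P_i)$ has residue $c_iw_i(\tau(P_i))$ at $P_i$. The residue theorem on $C$ gives $c_3\rho(\tau)=0$. As $\rho\neq0$, all $c_i$ vanish again.

In both cases $\tau'$ is regular and $\tau''$ is constant. The conditions \eqref{glue} for $i=1,2$ determine $\tau''$ from $\tau'$. The condition for $i=3$ is then $\rho(\tau')=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lift}]
Put $\mu_0=\mu(H^2)$. By \eqref{mu} on the geometric generic fibre, the flat group scheme $\ker\phi_H\subset\cA$ is killed by $(H^3)/3$. So $\mu_0$ extends to a homomorphism $\cA^\vee\to\cA$. Let $f\colon C\to A$ be as in Lemma~\ref{general}, so that $\mu(f)=c\mu_0$. By Proposition~\ref{deform}, it is enough to attach elliptic curves to $C$ so as to obtain a rigid morphism $f'$ with $\mu(f')\in\Z\mu_0$.

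All elliptic curves will be attached to the original component $C$, at points not used before. The map $C\to\mathbf P(\Lie A/kv)$ given by the tangent direction pulls $\cO(1)$ back to $\omega_C$, so it is not constant. Hence $w_1$ and $w_2$ are independent for general $P_1,P_2\in C$.

\smallskip
\emph{Step 1: making the curve rigid.} Suppose that the curve constructed so far has a normal field which is not a translation. By Lemma~\ref{attach}, it is determined by its restriction $\tau\in H^0(C,N_f)$, and $\tau$ is not a translation. Choose general $P_1,P_2$. After subtracting a translation, we have $w_1(\tau(P_1))=w_2(\tau(P_2))=0$. The section $v$ of $N_f$ vanishes nowhere, and $\tau$ is not a constant multiple of it. Thus $\tau\wedge v\ne0$, and $w_3(\tau(P_3))\neq0$ for general $P_3$.

By Lemma~\ref{three}, a translate of some $e\equiv e_0\pmod p$ passes through $f(P_1)$, $f(P_2)$ and $f(P_3)$. Since $\rho(\tau)\ne0$, attaching it lowers the dimension of the space of normal fields by one. After finitely many steps the curve is rigid.

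\smallskip
\emph{Step 2: a positive relation.} Let $\Lambda$ be the lattice of symmetric homomorphisms $A^\vee\to A$. Since $A$ is isogenous to $E^3$, we may identify $\Hom(E,A)\otimes\mathbf R$ with $\mathbf H^3$, where $\mathbf H$ denotes the quaternions, and $\Lambda\otimes\mathbf R$ with the Hermitian $3\times3$ matrices over $\mathbf H$. Then $\mu(e)=e\bar e^{\,t}$, and $\mu_0$ is positive definite. So $\mu_0$ lies in the interior of a cone spanned by finitely many positive semidefinite matrices of rank one. This remains true if their directions are slightly perturbed.

The directions of the vectors in a coset of a lattice are dense. By Lemma~\ref{three}, each of these matrices can be approximated in direction by some $\mu(e)$, where $e\equiv e_0\pmod p$ and a translate of $e$ passes through a new general pair of points of $C$. Attach these curves. By Lemma~\ref{attach}(1), the result is still rigid.

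Let $e_1,\dots,e_d$ be all the homomorphisms used in Steps 1 and 2. The $\mu(e_j)$ span $\Lambda\otimes\Q$, and $\mu_0$ is in the interior of the cone they generate. Hence there are positive integers $n_j$ with
\begin{equation}\label{positive}
\textstyle\sum_j n_j\,\mu(e_j)\in\Z\mu_0.
\end{equation}

\smallskip
\emph{Step 3: multiplicities prime to $p$.} Choose $s\ge1$ such that $p^s\Lambda\subset p\sum_j\Z_{(p)}\mu(e_j)$. For each $j$, attach a translate of some $e_j'\equiv e_j\pmod{p^s}$ at a new general pair of points. The curve remains rigid. Since $\sum_j(\mu(e'_j)-\mu(e_j))\in p^s\Lambda$, clearing denominators gives a relation
\[
\textstyle m'\sum_j\mu(e_j')-\sum_j l_j\,\mu(e_j)=0
\]
with integers $m'>0$ and $l_j$, all prime to $p$. Adding a large positive multiple of $p$ times \eqref{positive}, we obtain
\[
\textstyle m'\sum_j\mu(e_j')+\sum_jm_j\,\mu(e_j)\in\Z\mu_0
\]
with all $m_j$ positive and prime to $p$.

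Replace the component corresponding to $e_j$ by a connected \'etale cover of degree $m_j$, and the one corresponding to $e'_j$ by a connected \'etale cover of degree $m'$. Attach them at the same points of $C$. The conclusion of Lemma~\ref{attach} depends only on these points, so the resulting morphism $f'$ is rigid. It satisfies $\mu(f')\in\Z\mu_0$, as required.
\end{proof}

\section{Proof of the main result}\label{sec5}

We first place a given threefold in a family to which Theorem~\ref{lift} applies.

\begin{lemma}\label{family}
Let $A$ be a non-supersingular abelian threefold over $k$ of $p$-rank at most $1$. There are an integral $k$-variety $Y$ and an abelian scheme $\cA\to Y$ such that some closed fibre is supersingular, and the closed fibres related to $A$ by an isogeny of degree prime to $p$ lie over a dense subset of $Y$.
\end{lemma}

\begin{proof}
Up to an isogeny of degree prime to $p$, we can write $A=B/K$, where $B$ is principally polarized and $K\subset B[p^s]$. Let $Z$ be the closure of the prime-to-$p$ Hecke orbit of $B$, in the moduli space of principally polarized threefolds with a fine level structure prime to $p$.

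The variety $Z$ contains a supersingular point (cf.\ \cite{Chai}). Here is one way to see this. By the Hecke orbit theorem \cite[Thm.~I]{DvH}, $Z$ contains the central leaf of $B$, which is the locus where the quasi-polarized $p$-divisible group is isomorphic to that of $B$. If the $p$-rank is $1$, the leaf contains $E\times S$ for a fixed principally polarized supersingular surface $S$ and all ordinary elliptic curves $E$. Now let $E$ specialize to a supersingular curve. If the $p$-rank is $0$, the leaf is quasi-affine of positive dimension and closed in its Newton stratum \cite{Oort01,Oort04}. Its closure is complete, because the locus of $p$-rank zero is complete. A boundary point has a higher Newton polygon, so it is supersingular.

Let $Z'\to Z$ be the projective scheme parametrizing finite flat subgroups, of the same order as $K$, in the $p^s$-torsion of the universal abelian scheme. For each point $y$ of the orbit, a prime-to-$p$ isogeny $B\to B_y$ carries $K$ to a subgroup $K_y$, and $B_y/K_y$ is related to $A$ by an isogeny of degree prime to $p$. The closure of the points $(y,K_y)$ in $Z'$ surjects onto $Z$. Let $Y$ be an irreducible component of this closure containing a point over the supersingular locus, and let $\cA$ be the universal quotient.
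\end{proof}

\begin{proposition}\label{infinite}
Let $A$ be an abelian threefold over $k$ of $p$-rank at most $1$. Then $\CH^2(A)/p$ is infinite.
\end{proposition}

\begin{proof}
If $A$ is supersingular, this follows from Lemma~\ref{alg} and Propositions~\ref{exist} and~\ref{intross}. Otherwise, let $\cA\to Y$ be as in Lemma~\ref{family}, with supersingular fibre $A_0$ at $y_0$. Put $R=k[[t]]$. There is a morphism $\Spec R\to Y$ sending the closed point to $y_0$ and the generic point to the generic point. To construct it, take a smooth point over $y_0$ on the normalized blow-up at $y_0$, and send local coordinates to algebraically independent elements of $tR$.

The geometric generic fibre of $\cA_R$ has $p$-rank at most $1$. By Proposition~\ref{exist} and flat base change, the finitely generated $R$-module $Q_{10}(\cA_R)^-$ is nonzero. Since $\Omega^1/B_{10}$ is flat over $R$, the map $Q_{10}(\cA_R)/t\to Q_{10}(A_0)$ is injective. So there is an odd class $\theta\in Q_{10}(\cA_R)$ whose restriction $\theta_0$ to $A_0$ is nonzero.

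Fix $N\ge1$. One-cycles modulo homological equivalence form a finitely generated group. By Proposition~\ref{intross}, there are therefore homologically trivial cycles $z_1,\dots,z_N$ on $A_0$ such that the elements $\int_{z_i}\theta_0\in k$ are linearly independent over $\F_p$. Apply Theorem~\ref{lift} to each $z_i$ to get $f_i\colon\cC_i\to\cA_R$. By Lemma~\ref{alg}, the element $\int_{f_i}\theta\in R$ reduces to $\int_{z_i}\theta_0$. So the elements $\int_{f_i}\theta$ are linearly independent over $\F_p$.

Over $k((t))$, the class $\theta$ and the morphisms $f_i$ descend to a finitely generated $k$-subalgebra $S\subset k((t))$ equipped with a dominant morphism $\Spec S\to Y$. After enlarging $S$, we may assume that the $p^N-1$ nontrivial $\F_p$-linear combinations of the $\int_{f_i}\theta$ are units in $S$. The image of $\Spec S$ contains a dense open subset of $Y$. Hence there is a point $y\in(\Spec S)(k)$ with an isogeny $\pi\colon A\to\cA_y$ of degree prime to $p$.

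The fibres of the $f_i$ at $y$ have $\F_p$-linearly independent integrals. By Lemma~\ref{alg}, their classes in $\CH^2(\cA_y)/p$ are linearly independent. Since $\pi_*\pi^*=\deg\pi$, pullback embeds $\CH^2(\cA_y)/p$ in $\CH^2(A)/p$. Thus $\CH^2(A)/p$ has dimension at least $N$, and $N$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The implication $(1)\Rightarrow(2)$ is Proposition~\ref{infinite}.

By a theorem of Soul\'e \cite{Sou}, homologically trivial one-cycles on an abelian variety over $k$ are torsion. Let $T\subset\CH^2(A)$ be the subgroup they form. Then $\CH^2(A)/T$ is finitely generated. The algebraically trivial cycles form a divisible subgroup $D\subset T$, so $T\simeq D\oplus\Griff^2(A)$. This gives $(3)\Rightarrow(4)$. If $\Griff^2(A)[p]$ is finite, the $p$-primary part of $\Griff^2(A)$ is the sum of a finite group and a divisible group. Then $T/p$ is finite, and so is $\CH^2(A)/p$. This gives $(2)\Rightarrow(3)$.

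The implication $(4)\Rightarrow(1)$ is essentially contained in \cite{GS}; we recall the argument. The Zariski sheaf $\mathcal K_2$ on $A$ has no $p$-torsion \cite{Sus}, and $\mathcal K_2/p\simeq\Omega^2_{\log}$ \cite{BK}. Since $\CH^2(A)=H^2(A,\mathcal K_2)$, the group $\CH^2(A)[p]$ is a quotient of
\[
H^1_{\mathrm{Zar}}(A,\Omega^2_{\log})\subset H^1_{\text{\'et}}(A,\Omega^2_{\log}).
\]
If the $p$-rank of $A$ is at least $2$, all the groups $H^j(A,W\Omega^2)$ are finitely generated over $W(k)$ \cite[\S6.3]{Ill83}. On such a module, $1-F$ is surjective and its kernel is finitely generated over $\Z_p$. By \cite[I.5.7]{Ill79}, the groups $H^j_{\text{\'et}}(A,W\Omega^2_{\log})$ are then finitely generated over $\Z_p$, and $H^1_{\text{\'et}}(A,\Omega^2_{\log})$ is finite. Hence $\CH^2(A)[p]$ is finite.
\end{proof}

\end{document}
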